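\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\Rey}{\textup{\textbf{Re}}}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\tL}{\widetilde L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}

\title[Viscous selection of the Kutta flow]{Viscous selection of the Kutta--Joukowski flow\\ past an airfoil with slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An ideal fluid can stream past an airfoil with any circulation, and therefore with any lift. Aerodynamics removes this ambiguity by the Kutta condition, which asks for a finite velocity at the sharp trailing edge and is commonly attributed to viscosity. We derive this condition from the steady Navier-Stokes equations in the plane, for walls that obey Navier's friction law with a slip length independent of the Reynolds number $\Rey$. The profile need not be thin or symmetric. Its trailing edge may have any acute angle, and the incidence may be anything below a right angle. For all large $\Rey$ we construct steady viscous flows which converge uniformly to the Kutta flow. The force on the profile equals the Kutta--Joukowski lift up to an error $O(\Rey^{-1/2+\sigma})$, for any $\sigma>0$. The vorticity created along the wall is controlled by a maximum principle that is insensitive to $\Rey$. The edge emits one additional, unbounded mode, whose amplitude is fixed by requiring the pressure to be single-valued.
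\end{abstract}

\maketitle

\section{Introduction}

Predicting the lift on a wing section is among the oldest tasks of theoretical aerodynamics. Ideal flow theory gives an incomplete answer. For each real $\Gamma$ there is a potential flow $U_\Gamma$ past the profile with clockwise circulation $\Gamma$ and the prescribed velocity at infinity. In units where the density and the free-stream speed are one, it produces the lift $\Gamma$. Kutta \cite{Kutta} and Joukowski \cite{Jouk} observed that, if the profile has a sharp trailing edge, exactly one value $\Gamma_K$ keeps the velocity finite there. The rule that the fluid chooses $U_K:=U_{\Gamma_K}$ is the \emph{Kutta condition}.

This rule does not follow from the Euler equations. The accepted explanation is that it records the effect of a small viscosity \cite{Crighton}. In mathematical terms, one asks whether there are steady viscous flows past a lifting profile which converge to $U_K$ as the viscosity vanishes. We know of no proof of this, for any wall law.

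We answer the question for walls with friction and slip. The system we study is
\begin{align}
u^\nu\cdot\nabla u^\nu&=-\nabla p^\nu+\nu\Delta u^\nu &&\text{in }\ \Omega,\label{ns1}\\
\nabla\cdot u^\nu&=0 &&\text{in }\ \Omega,\\
u^\nu\cdot\hat n&=0 &&\text{on }\ \p\Omega\setminus\{x_e\},\\
2(D(u^\nu)\hat n)\cdot\hat\tau+\alpha\,u^\nu\cdot\hat\tau&=0 &&\text{on }\ \p\Omega\setminus\{x_e\},\label{navier}\\
u^\nu&\to e_1 &&\text{as }\ |x|\to\infty.\label{ns2}
\end{align}
Here $\Omega\subset\mathbb R^2$ is the exterior of the profile, $x_e$ is the trailing edge, $D(u)$ is the symmetric part of $\nabla u$, and $\hat n,\hat\tau$ are the outer normal and the tangent of $\p\Omega$. The non-dimensional parameters are
\begin{itemize}
\item $\nu=\Rey^{-1}$, the viscosity,
\item $\alpha\geq0$, the inverse slip length,
\item $\vartheta_e$, the angle of the trailing edge,
\item $\beta$, the incidence, measured from the direction of zero lift.
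\end{itemize}
Precise definitions are in \S\ref{sec:system}. In the unit of length chosen there, $\Gamma_K=4\pi\sin\beta$. The following statement collects Theorems \ref{thm:exist} and \ref{thm:limit} below.

\begin{thm*}
Let the profile be smooth except for a trailing edge of angle $0<\vartheta_e<\pi/2$. Fix $|\beta|<\pi/2$, $\alpha\geq0$ and $\sigma>0$. For all sufficiently large $\Rey$, the system \eqref{ns1}--\eqref{ns2} has a solution $u^\nu$ such that
\be
\|u^\nu-U_K\|_{L^\infty(\Omega)}=O\big(\Rey^{-\frac12+\frac{\vartheta_e}{2\pi}+\sigma}\big).
\ee
Its circulation $\Gamma^\nu$ along any fixed contour around the profile, and the force $F^\nu$ on the profile, satisfy
\be
\Gamma^\nu=\Gamma_K+O(\Rey^{-\frac12+\sigma}),\qquad F^\nu=\Gamma_K\,e_2+O(\Rey^{-\frac12+\sigma}).
\ee
\end{thm*}

\noindent The theorem concerns a fixed positive slip length, which may be arbitrarily small. It makes no claim about no-slip walls, or about uniqueness or stability of the steady flow.

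Existing explanations of the Kutta condition are formal. Howarth \cite{Howarth} determined the circulation by requiring that the two boundary layers deliver no net vorticity to the wake; see also Sears \cite{Sears}. Brown and Stewartson \cite{BS70} analyzed the trailing edge of a plate at small incidence by triple-deck asymptotics. The status of the condition is still debated, and an inviscid variational principle has been proposed in its place \cite{GT22,Taha26}. For stress-free bodies, matched expansions about potential flow go back to Moore \cite{Moore} and were recently carried out for the circular cylinder in \cite{KRGS}. These bodies have no edge and no lift.

On the rigorous side, even the existence of the viscous flows is an obstacle. With no-slip walls, the plane exterior problem of Leray \cite{Leray} is solved for small $\Rey$ \cite{FS67,KR}. It remains open for large $\Rey$; see \cite{Amick} and the recent account in \cite{KZ26}. With slip, Konieczny \cite{Kon} constructed weak solutions for large data, but did not study their inviscid limit. Steady inviscid limits have been justified near flat no-slip walls \cite{GVM,GI} and in a periodic channel with Navier friction \cite{CWW26}. In those geometries there is no circulation to select. For unsteady flow with Navier friction in smooth bounded domains, the inviscid limit holds on finite time intervals \cite{CMR,LNP}. There the circulation is inherited from the initial data.

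Our starting point is the mechanism used by Drivas and La \cite{DL} to prove drag reduction by wall-grafted polymers, which builds on Lopes Filho, Nussenzveig Lopes and Planas \cite{LNP}. Their wall law expresses the boundary vorticity through the boundary \emph{velocity}, with coefficients independent of $\Rey$. The maximum principle then bounds the vorticity everywhere by a quantity of lower order. Steady states of their model obey \eqref{navier}, and we use the same mechanism to control the vorticity created along the two sides of the profile.

For a lifting profile this bounded vorticity is not enough. The two sides generally emit unequal amounts, and a net flux of vorticity makes the pressure multi-valued. The imbalance is repaired at the edge. Since the fluid sees a re-entrant corner there, finite dissipation forbids the singular potential flow but allows one unbounded vorticity mode. This exchange is familiar for hinged plates with concave corners \cite{NS07}. We show that the edge mode carries a definite flux downstream, choose its amplitude according to Howarth's criterion, and prove that the velocity it induces is small when $\vartheta_e<\pi/2$. The vanishing net flux has a second use. Through a Bernstein-type argument for the total head, it gives the decay of the wake that is needed in the whole plane, where no symmetry is available.

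\section{The Navier-Stokes -- Airfoil System}\label{sec:system}

\subsection{Assumptions and notion of solution}
We identify $\mathbb R^2$ with $\mathbb C$ and write $E=\{|\zeta|>1\}$.
\begin{enumerate}[label=$(A_{\arabic*})$]
\item \emph{Profile.} $\Omega$ is the exterior of a Jordan curve which is $C^\infty$ except at one point $x_e$. Two arcs, each smooth up to $x_e$, meet there at an angle $\vartheta_e\in(0,\pi/2)$ measured inside the profile. We set
\[
k:=1-\vartheta_e/\pi\in(1/2,1).
\]
\item \emph{Incidence.} Let $f:E\to\Omega$ be the conformal map with $f(\infty)=\infty$ and $f(1)=x_e$. Choose the unit of length so that $f'(\infty)=e^{-i\beta}$. We assume $|\beta|<\pi/2$.
\item \emph{Wall law.} The constant $\alpha\ge0$ does not depend on $\nu$.
\end{enumerate}
The map $f$ is smooth up to the unit circle away from $\zeta=1$, with nonvanishing derivative. The quotients $(f(\zeta)-x_e)/(\zeta-1)^{1+k}$ and $f'(\zeta)/(\zeta-1)^k$ have finite nonzero limits at $\zeta=1$ \cite[Theorems 3.5, 3.6 and 3.9]{Pomm}. Thus
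\be\label{fprime}
|f'|\asymp d^{k}\quad\text{in }E,\qquad d:=|\zeta-1|/|\zeta|,
\ee
where $\asymp$ denotes comparability up to constants, and $|f-x_e|\asymp d^{1+k}$ near $\zeta=1$.

By a \emph{solution} we mean a pair $(u,p)$ which is smooth on $\overline\Omega\setminus\{x_e\}$, satisfies \eqref{ns1}--\eqref{ns2}, and has $u\in H^1$ near $x_e$. Appendix \ref{app:edge} shows that it is then a weak solution in the usual sense, so nothing is hidden at the edge. The force is the momentum flux
\be\label{force}
F=\oint_{\mathcal C}\big(-p\,\mathbb I+2\nu D(u)-u\otimes u\big)N\,\rmd S
\ee
through any contour $\mathcal C$ around the profile, with outer normal $N$.

\subsection{Potential flows and streamline coordinates}
The flow $U_\Gamma$ has complex velocity $W_\Gamma'/f'$, where
\[
W_\Gamma(\zeta)=e^{-i\beta}\zeta+\frac{e^{i\beta}}{\zeta}+\frac{i\Gamma}{2\pi}\log\zeta-2\cos\beta .
\]
Since $W'_\Gamma(1)=i(\Gamma/2\pi-2\sin\beta)$, it is unbounded at the edge unless $\Gamma=\Gamma_K:=4\pi\sin\beta$. Write $W=W_{\Gamma_K}=\xi+i\eta$. Then
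\be\label{q}
W'=e^{-i\beta}\frac{(\zeta-1)(\zeta-\zeta_0)}{\zeta^2},\qquad \zeta_0:=-e^{2i\beta}\neq1,\qquad q:=|W'|=d\,d_0,
\ee
with $d_0:=|\zeta-\zeta_0|/|\zeta|$. The point $\zeta_0$ is the front stagnation point. Near the edge, $W\sim\cos\beta\,(\zeta-1)^2$.

In polar coordinates, $\eta=(r-1/r)\sin(\vartheta-\beta)+2\sin\beta\log r$. It has exactly two zeros on each circle $r>1$. They form two curves, running from $1$ and from $\zeta_0$ to infinity, which cut $E$ into the Jordan domains $E_\pm=\{\pm\eta>0\}$. A positive harmonic function on a half-plane that vanishes on the boundary is linear. Hence the branch of $W$ with $W(1)=0$ maps $E_\pm$ conformally onto the half-plane $\{\pm\eta>0\}$. The curve from $1$ goes to $(0,\infty)$, the arc of the unit circle to a segment $[-\ell_\pm,0]$, and the curve from $\zeta_0$ to $(-\infty,-\ell_\pm)$. The two branches agree on the first curve and differ by a real constant on the last.

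Because $\xi$ is multi-valued, we need a substitute. Let $\ell=\min\ell_\pm$. On each $E_\pm$ choose a smooth function $X=X(\xi)$ with $0<c\le X'\le1$ and
\[
X=\xi\quad\text{for }\xi\geq-\ell/3,\qquad X=\xi+\ell_\pm-\ell\quad\text{for }\xi\le-\ell_\pm+\ell/3 .
\]
Then $X$ is smooth and single-valued on $\overline E$, with $X(1)=0$ and $X(\zeta_0)=-\ell$. The region $\{X>0\}$ is the half-plane $\{\xi>0\}$. By \eqref{q},
\be\label{rho}
\rho:=|X|+|\eta|\asymp d^2|\zeta|,\qquad \rho_0:=|X+\ell|+|\eta|\asymp d_0^2|\zeta| .
\ee
From now on $\nabla,\Delta,\rmd A$ refer to the variable $\zeta$, and $\tn,\tD$ to the local coordinates $(\xi,\eta)$. Thus $|\nabla\theta|=q|\tn\theta|$, $\Delta=q^2\tD$ and $\rmd\xi\rmd\eta=q^2\rmd A$. The use of such coordinates for convection and diffusion goes back to Boussinesq and von Mises.

\subsection{Vorticity formulation}
Let $u=(\p_{x_2}\psi,-\p_{x_1}\psi)$ and $\omega=\p_{x_2}u_1-\p_{x_1}u_2$. If $u\cdot\hat n=0$, then \eqref{navier} is equivalent to $\omega=-(\alpha+2\kappa)\p_{\hat n}\psi$ \cite[Lemma 2.1]{CMR}. Here $\kappa$ is the curvature of the profile, positive where it is convex, and it is bounded by $(A_1)$. The steady vorticity equation is conformally invariant. We therefore seek functions on $E$ with
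\begin{align}
L\omega:=\psi_{\zeta_2}\omega_{\zeta_1}-\psi_{\zeta_1}\omega_{\zeta_2}-\nu\Delta\omega&=0,\qquad \Delta\psi=|f'|^2\omega&&\text{in }\ E,\label{vort1}\\
\psi=0,\qquad \omega&=g:=(\alpha+2\kappa)\,\p_r\psi/|f'|&&\text{on }\ \p E\setminus\{1\}.\label{vort2}
\end{align}
Note that $L=q^2\tL$, where $\tL=\psi_\eta\p_\xi-\psi_\xi\p_\eta-\nu\tD$. The momentum equation \eqref{ns1} says that the total head $H=p+|u|^2/2$ satisfies
\be\label{head}
\rmd H=\omega\,\rmd\psi+\nu\,(\omega_\eta\,\rmd\xi-\omega_\xi\,\rmd\eta).
\ee
The form on the right has the same expression in every oriented conformal chart. It is closed exactly when $L\omega=0$. To obtain a pressure, we must also make its period around the profile vanish.

We invert the Laplacian with the kernel
\be\label{green}
\mathcal G(\zeta,z)=\frac1{2\pi}\log\frac{|\zeta-z|}{|1-\zeta\bar z|}+\frac{P(z)}{2\pi}\log|\zeta|,\qquad P(z):=\frac{|z|^2-1}{|z-1|^2}.
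\ee
The first term is the Dirichlet Green function of $E$. The second adjusts the circulation. Differentiating,
\[
4\pi\,\p_\zeta\mathcal G=\frac{\zeta-1}{\zeta}\left[\frac{z}{(z-1)(\zeta-z)}+\frac{\bar z}{(\bar z-1)(\zeta\bar z-1)}\right].
\]
Since $|\zeta\bar z-1|\geq|\zeta-z|$ for $\zeta,z\in E$, we obtain
\be\label{kernel}
|\nabla_\zeta\mathcal G(\zeta,z)|\le\frac{d(\zeta)}{\pi\,d(z)\,|\zeta-z|}.
\ee

\section{Steady solutions at high Reynolds number}

Throughout, $\ve:=\nu^{1/2}$, and we fix
\[
0<\delta\le(2k-1)/20,\qquad b:=(1-\delta)/2\in(2/5,1/2).
\]
The constants $c,C$ depend only on $\Omega$, $\alpha$ and $\delta$.

\begin{thm}[Existence]\label{thm:exist}
Assume $(A_1)$--$(A_3)$. There is $\nu_0>0$ such that for $0<\nu<\nu_0$ the system \eqref{ns1}--\eqref{ns2} has a solution whose stream function $\psi=\eta+\phi$ and vorticity $\omega$ satisfy
\be\label{mainest}
|\nabla\phi|\le C\ve^{1-3\delta}\,d\,(d+\ve)^{2k-2}\,|\zeta|^{-2/7}\quad\text{in }E,\qquad\quad \|\omega\|^2_{L^2(\Omega)}\le C\ve^{1-3\delta}.
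\ee
The Dirichlet integral of $u^\nu$ over a fixed neighborhood of $x_e$ is bounded independently of $\nu$.
\end{thm}

The solution will be a fixed point in the set $\cK$ of all $\phi\in C^1(\overline E)$ which vanish on $\p E$ and obey
\be\label{K}
|\nabla\phi|\le\min\{\ve^\delta d,\ \ve^{5/6}\},\qquad |\Delta\phi|\le\ve^{-2\delta}d^{2k-1}|\zeta|^{-1/2},
\ee
the second bound being understood in distributions.

\subsection{A priori estimates}
Fix $\phi\in\cK$, put $\psi=\eta+\phi$ and $s=\psi/\ve$, and let $L$ be the linear operator in \eqref{vort1}. Its drift is bounded and divergence-free, and $\psi\in W^{2,p}_{loc}(\overline E)$ for all $p<\infty$. The elliptic theory we need is recalled in Appendix \ref{app:ell}. We write $o(1)$ for quantities which tend to zero with $\ve$, uniformly in $\zeta$ and $\phi$, and we always take $\ve$ small.

The perturbation may displace the front stagnation point, so we set aside the region
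\[
Z:=\{\zeta\in E:|\zeta-\zeta_0|<R\},\qquad R:=\ve^{4/5}.
\]
Integrating \eqref{K} along rays gives $|\phi|\le C\ve^\delta d^2|\zeta|$ and $|\phi|\le\ve^{5/6}d_0|\zeta|$. Together with \eqref{q}, \eqref{rho} and \eqref{K}, this yields
\begin{align}
|\tn\psi-(0,1)|=o(1),\qquad |\psi|\le C\rho_0&&&\text{in }\ E\setminus Z,\label{c1}\\
|\psi-\eta|=o(1)\rho,\qquad \rho\asymp|X|+|\psi|&&&\text{in }\ E,\label{c2}\\
|\tD\psi|\le\ve^{-2\delta}d^{2k-3}d_0^{-2}|\zeta|^{-1/2}&&&\text{in }\ E.\label{c3}
\end{align}

We use three comparison functions, adapted to the wall, the wake and the edge:
\be\label{barriers}
S_1=\frac{A(X)}{(1+s^2)^2},\qquad S_2=t^{-b}\,G\Big(\frac{s}{\sqrt t}\Big),\qquad S_3=\frac{e^{X/4\nu}}{\cosh(\lambda\eta/\nu)},
\ee
where
\[
A(X)=e^{\Lambda X}\Big(X+\ell+\sqrt{(X+\ell)^2+\nu}\Big)^{1/2},\qquad t=X+K\nu,\qquad G(y)=Me^{-y^2/4}+(1+y^2)^{-2}.
\]

\begin{lemma}[Barriers]\label{lem:bar}
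The constants $\Lambda,K,M\geq1$ and $\lambda>0$ can be chosen so that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $LS_1\ge0$ in $E\setminus Z$. In $Z$, $S_1\asymp\ve^{1/2}$ and $|LS_1|\le CR^2\ve^{-1/2}$.
\item $\tL S_2\geq cS_2/t$ in $\{X\geq\nu\}$.
\item $LS_3\ge0$ in $E\setminus Z$, and $|LS_3|\le e^{-c/\nu}$ in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a function $\Theta(X,s)$, the chain rule gives
\be\label{chain}
\tL\Theta=\psi_\eta X'\Theta_X-|\tn\psi|^2\Theta_{ss}-\ve\,\tD\psi\,\Theta_s-2\ve\psi_\xi X'\Theta_{Xs}-\nu\big(X'^2\Theta_{XX}+X''\Theta_X\big).
\ee

(i) Let $a=A'/A=\Lambda+\frac12((X+\ell)^2+\nu)^{-1/2}$. Then $|A''|\le Ca^2A$ and $\nu a=o(1)$. Also $|\p_s^2S_1|\le CS_1$ and $|\p_sS_1|\le C\min\{1,|s|\}S_1$. By \eqref{c1}, outside $Z$,
\[
\tL S_1/S_1\geq ca-C-C\min\{\ve,|\psi|\}\,|\tD\psi|,
\]
with $c,C$ independent of $\Lambda$. We bound the last product using \eqref{c1}--\eqref{c3}. Near $\zeta=1$ it is at most $C\ve^{-2\delta}\min\{\ve,d^2\}d^{2k-3}\le C\ve^{k-1/2-2\delta}$. Near $\zeta_0$ it is at most $C\ve^{-2\delta}\min\{\ve,\rho_0\}/\rho_0\le C\ve^{1-2\delta}a$. Elsewhere it is at most $C\ve^{1-2\delta}$. It is thus $o(1)a$, and $\tL S_1\ge0$ once $\Lambda$ is large.

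In $Z$ we have $|X+\ell|+|\psi|\le CR^2=o(1)\ve$, so $S_1\asymp\ve^{1/2}$. Moreover $q+|\nabla\psi|\le CR$, $a\le C/\ve$, $|s|\le CR^2/\ve$ and $|\Delta\psi|\le C\ve^{-2\delta}$. After multiplication by $q^2$, each term of \eqref{chain} is bounded by $CR^2\ve^{-1}S_1$.

(ii) The operator $\mathcal A=-\p_y^2-\frac y2\p_y-b$ satisfies $\mathcal Ae^{-y^2/4}=(\frac12-b)e^{-y^2/4}$, and $\mathcal A(1+y^2)^{-2}\sim(2-b)y^{-4}$ as $|y|\to\infty$. So for $M$ large, $\mathcal AG\geq cG$, that is, $(\p_t-\p_s^2)S_2\ge cS_2/t$. Further, $G\asymp(1+y^2)^{-2}$ and $(1+|y|)^j|G^{(j)}|\le CG$ for $j=1,2$. Since $X=\xi$ in the region considered, \eqref{chain} and \eqref{c1} give
\[
t\,\tL S_2/S_2\geq c-o(1)-C\ve\sqrt t\,|\tD\psi|-C\nu/t .
\]
The last term is at most $C/K$, which fixes $K$. In $\{X\ge\nu\}$ we have $t\le Cd^2|\zeta|$, $d\geq c\ve$ and $d_0\geq c$. Hence, by \eqref{c3},
\be\label{smallDelta}
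\ve\sqrt t\,|\tD\psi|\le C\ve^{1-2\delta}d^{2k-2}\le C\ve^{2k-1-2\delta}=o(1).
\ee

(iii) Outside $Z$, direct computation gives $\nu\tL S_3/S_3\geq X'(\frac14\psi_\eta-\frac1{16})-\lambda^2-o(1)$, which is positive for small $\lambda$. In $Z$ we have $X\le-\ell/2$, so $S_3$ and its derivatives are exponentially small.
\end{proof}

The failure of $S_1$ in $Z$ is harmless, because a divergence-free drift cannot trap a source.

\begin{lemma}[Comparison]\label{lem:comp}
Let $O\subset E$ be open and bounded, and let $\theta\in H^1_{loc}(O)\cap C(\overline O)$. If $L\theta\le\nu\mathbf 1_Z$ in $O$ and $\theta\le S_1$ on $\p O$, then $\theta\le2S_1$ in $O$.
\end{lemma}

\begin{proof}
We have $L(\theta-S_1)\le CR^2\ve^{-1/2}\mathbf 1_Z$. Lemma \ref{lem:stamp} gives $\theta-S_1\le C\nu^{-1}R^4\ve^{-1/2}=C\ve^{7/10}$, which is less than $S_1$ on $\overline Z$. Now apply the maximum principle to $\theta-2S_1$ in $O\setminus\overline Z$.
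\end{proof}

Suppose $L\theta=0$ in $\{X>0\}$ and $\theta=O(|\eta|^{-4})$ as $|\eta|\to\infty$, locally uniformly in $\xi$. By the interior estimate \eqref{gradest}, $\tn\theta$ decays in the same way. The \emph{flux}
\be\label{flux}
\cF[\theta]:=\int_{\mathbb R}\big(\psi_\eta\theta-\nu\theta_\xi\big)(\xi,\eta)\,\rmd\eta
\ee
is then independent of $\xi>0$. We first treat the vorticity created along the wall. This is where the mechanism of \cite{DL,LNP} enters: the data $g$ in \eqref{vort2} involve only the velocity.

\begin{lemma}[Wall vorticity]\label{lem:wall}
There is a unique $\omega_w\in H^1_{loc}(E)\cap C(\overline E)$ with $L\omega_w=0$, $\omega_w=g$ on $\p E$, and $\omega_w\to0$ at infinity. It satisfies
\[
|\omega_w|\le CS_1\ \text{ in }E,\qquad |\omega_w|\le CS_2\ \text{ in }\{X\geq1\},\qquad |\cF[\omega_w]|\le C\ve .
\]
\end{lemma}

\begin{proof}
By \eqref{fprime}, \eqref{q} and \eqref{K}, $|g|\le Cd^{1-k}$ and $|g|\le C(d_0+\ve^{5/6})$. So $g$ is continuous on $\p E$. There $s=0$ and $X+\ell\asymp d_0^2$, whence $|g|\le CS_1$.

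Solve the Dirichlet problem in $E_n=\{1<|\zeta|<n\}$ with zero data on $|\zeta|=n$. Lemma \ref{lem:comp} gives the first bound. On the line $X=1$ we have $S_1\asymp S_2$, so the second follows from the maximum principle in $E_n\cap\{X>1\}$. Let $n\to\infty$ along a subsequence. By \eqref{c2}, the two bounds force the limit to vanish at infinity, uniformly for $\phi\in\cK$. Uniqueness follows from the maximum principle. Finally, on $X=1$, \eqref{gradest} gives $|\omega_w|+\nu|\tn\omega_w|\le C(1+s^2)^{-2}$, and $\rmd\eta\le2\ve\,\rmd s$. This bounds the flux.
\end{proof}

Next comes the unbounded mode. The function $P$ in \eqref{green} is harmonic and positive in $E$, vanishes on $\p E\setminus\{1\}$, and satisfies $P+d|\nabla P|\le C/d$. Let $\chi$ be a standard cutoff equal to $1$ for $|\zeta-1|\le\ve/2$ and to $0$ for $|\zeta-1|\geq\ve$.

\begin{lemma}[Edge mode]\label{lem:edge}
There is a unique solution $h$ of $Lh=0$ in $E$ such that $h-\chi P$ is continuous on $\overline E$ and vanishes on $\p E$ and at infinity. It is nonnegative, and
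\be\label{hbounds}
h\le Cd^{-1}e^{-c\rho/\nu}+C\ve^3S_1\ \text{ in }\{X\le\nu\},\qquad h\le C\ve^{-\delta}S_2\ \text{ in }\{X\geq\nu\},\qquad \cF[h]\geq c\ve .
\ee
\end{lemma}

\begin{proof}
Since $|\nabla\psi|\le Cd$, the function $Q=-L(\chi P)$ satisfies $|Q|\le C/d$ in $E$. It is supported in $|\zeta-1|\le\ve$, so $\|Q\|_{L^{3/2}}\le C\ve^{1/3}$. Solve $Lh'=Q$ in $E_n$ with zero boundary data, and set $h=\chi P+h'$. Lemma \ref{lem:stamp} gives
\be\label{hprime}
|h-\chi P|\le C\nu^{-1}\ve^{2/3}\ve^{1/3}=C/\ve .
\ee
As $\liminf h\geq0$ at every boundary point, $h\geq0$.

On $|\zeta-1|\le\ve$ we have $\rho\le C\nu$, and so $S_3\geq c$. By Lemma \ref{lem:bar}(iii), Lemma \ref{lem:comp} applies to $\theta=\ve^{-3}(h-C\ve^{-1}S_3)$ in $O=E_n\cap\{|\zeta-1|>\ve\}$. Thus $h\le C\ve^{-1}S_3+2\ve^3S_1$ in $O$. For $X\le\nu$ we have $S_3\le Ce^{-c\rho/\nu}$, and $d/\ve\le C(\rho/\nu)^{1/2}$ everywhere. With \eqref{hprime}, this proves the first bound in \eqref{hbounds}.

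On the line $X=\nu$ we have $d\geq c\ve$ and $|s|/\ve\le C\rho/\nu$. The first bound therefore gives
\[
h\le C\ve^{-1}(1+s^2/\nu)^{-2}\le C\ve^{-1}\nu^bS_2=C\ve^{-\delta}S_2 .
\]
The second bound follows from the maximum principle in $E_n\cap\{X>\nu\}$. Let $n\to\infty$; uniqueness again follows from the maximum principle.

For the flux, put $\mu(\xi)=\int h\,\rmd\eta$ for $\xi>0$. Since $h\geq0$ and $\psi_\eta\geq1/2$, \eqref{flux} gives $\nu\mu'\geq\mu/2-\cF[h]$. If $\mu$ exceeded $2\cF[h]$ somewhere, it would grow exponentially, contrary to the second bound. Hence $\cF[h]\geq\mu(\xi)/2$ for every $\xi>0$. Consider the segment $\xi=c_0\nu$, $|\eta|\le c_0\nu$. There $|\zeta-1|\asymp\sqrt{c_0}\,\ve$ and $|\arg(\zeta-1)|\le\pi/4$, so $P\geq c/(\sqrt{c_0}\,\ve)$. For a small fixed $c_0$, \eqref{hprime} yields $h\geq1/\ve$ on this segment. Thus $\mu(c_0\nu)\geq2c_0\ve$.
\end{proof}

We now define the vorticity associated with $\phi$ by cancelling the flux:
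\be\label{omegadef}
\omega:=\omega_w-\frac{\cF[\omega_w]}{\cF[h]}\,h .
\ee
By Lemmas \ref{lem:wall} and \ref{lem:edge}, the coefficient of $h$ is bounded independently of $\nu$.

\begin{lemma}[Vorticity bound]\label{lem:vort}
The form \eqref{head} built from $\psi$ and $\omega$ is exact in $E$, and
\begin{align}
|\omega|&\le C\ve^{-\delta}\,\frac{d_0+\ve^{1/2}}{d+|s|}&&\text{for }\ |\zeta|\le2,\label{near}\\
|\omega|&\le C\ve^{-\delta}\,\frac{|\zeta|^{7/10}}{(|\zeta|^{1/2}+|s|)^3}&&\text{for }\ |\zeta|\geq2.\label{far}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1: (Near field and upstream region)} By \eqref{rho} and \eqref{c2},
\be\label{dts}
d^2|\zeta|\le C(X+\ve|s|)\le C(t+s^2)\qquad\text{in }\{X\geq\nu\}.
\ee
Let $|\zeta|\le2$. We check that each term in the bounds for $\omega_w$ and $h$ obeys \eqref{near}. First, $S_1\le C(d_0+\ve^{1/2})(1+s^2)^{-2}$. Second, $d+|s|\le Cd(1+\sqrt{\rho/\nu})$, and $\rho\geq c$ near $\zeta_0$; this handles $d^{-1}e^{-c\rho/\nu}$. Third, in $\{X\geq\nu\}$ we have $d_0\geq c$ and $S_2\le C(t+s^2)^{-1/2}\le C/(d+|s|)$, by \eqref{dts}. This proves \eqref{near}.

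Let $|\zeta|\geq2$ and $X\le2$. Then $\rho\geq c$ and $|s|\le C\rho/\ve$. Where $X\geq\nu$, we have $S_2\le C(t+s^2)^{-2}$ and $t+s^2\geq c$. The same three terms therefore give
\be\label{upstream}
|\omega|\le C\ve^{-\delta}e^X(1+s^2)^{-2}.
\ee
Since $|\zeta|^{1/2}+|s|\le C(1+|X|)(1+|s|)$, this implies \eqref{far} for $X\le2$.

\smallskip
\noindent\textbf{Step 2: (The total head)} Integrate the closed form \eqref{head} around $\{-n<X<1,\ |\eta|<n\}$ and let $n\to\infty$. The side $X=1$ contributes $\cF[\omega]=0$. The other sides contribute nothing in the limit, by \eqref{upstream}, \eqref{c2} and \eqref{gradest}. So the form equals $\rmd H$ for a single-valued $H$.

In $\{\xi\geq1\}$ we have $|\omega|+\nu|\tn\omega|\le C\ve^{-\delta}S_2$, and hence $|\tn H|\le C\ve^{-\delta}S_2$. The limits of $H$ as $\eta\to\pm\infty$ exist and do not depend on $\xi$. They differ by $\cF[\omega]=0$, so we may take both to be zero. Integrating in $\eta$ from the end where $s$ has the same sign,
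\be\label{Hbound}
|H|\le C\ve^{1-\delta}\xi^{1/2-b}\big(1+|s|/\sqrt\xi\big)^{-3}.
\ee
From \eqref{head} we also get $\psi_\eta H_\xi-\psi_\xi H_\eta=\nu\tn\psi\cdot\tn\omega$ and $\tD H=\tn\psi\cdot\tn\omega+\omega\tD\psi$. Therefore
\be\label{LH}
\tL H=-\nu\,\omega\,\tD\psi .
\ee

\smallskip
\noindent\textbf{Step 3: (Decay of the wake)} The head is roughly an antiderivative of $\omega$, so we use Bernstein's device for gradient bounds. In $\{\xi\geq1\}$, let $Y=(Y_1,Y_2)=(\sqrt\xi\,\omega,\ 6H/\ve)$. By $\tL\omega=0$, \eqref{LH} and \eqref{smallDelta},
\begin{align*}
Y_1\tL Y_1&=\Big(\frac{\psi_\eta}2+\frac{\nu}{4\xi}\Big)\omega^2-\nu\omega\omega_\xi\le2\omega^2+\nu^2|\tn\omega|^2,\\
|Y_2\tL Y_2|&=6\ve|Y_2|\,|\omega|\,|\tD\psi|\le o(1)|Y|^2/t .
\end{align*}
On the other hand, \eqref{head} and \eqref{c1} give
\[
\nu|\tn Y_1|^2\geq\frac\nu2|\tn\omega|^2-\frac\nu4\omega^2,\qquad \nu|\tn Y_2|^2=36|\tn H|^2\geq17\omega^2-36\nu^2|\tn\omega|^2 .
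\]
Thus $\frac\nu3|\tn Y|^2\geq Y_1\tL Y_1$. Wherever $Y\neq0$, it follows that
\[
\tL|Y|^{4/3}\le\frac43|Y|^{-2/3}\Big(Y\cdot\tL Y-\frac\nu3|\tn Y|^2\Big)\le\frac{o(1)}{t}|Y|^{4/3}.
\]
For $\epsilon'>0$ put $\Sigma=C\ve^{-4\delta/3}S_2+\epsilon'e^{\xi}\cosh\eta$. By Lemma \ref{lem:bar}(ii) and \eqref{c1}, $\tL\Sigma\geq c\Sigma/t$. By \eqref{Hbound}, the ratio $|Y|^{4/3}/\Sigma$ is at most $1$ on $\xi=1$ if $C$ is large, and it tends to zero at infinity. Where it is positive, it is a subsolution of $\tL-2\nu\tn\log\Sigma\cdot\tn$. So it is at most $1$ everywhere. Letting $\epsilon'\to0$ and using $b>2/5$,
\[
|\omega|\le C\ve^{-\delta}\xi^{-1/2}S_2^{3/4}\le C\ve^{-\delta}\xi^{7/10}\big(\sqrt\xi+|s|\big)^{-3}\qquad\text{for }\xi\geq1.
\]
Since $\xi\le C|\zeta|\le C(\xi+s^2)$ by \eqref{dts}, this proves \eqref{far} in the remaining region.
\end{proof}

Finally, we recover a velocity from $\omega$. Define
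\be\label{Tdef}
\cT\phi(\zeta):=\int_E\mathcal G(\zeta,z)\,|f'(z)|^2\omega(z)\,\rmd A(z).
\ee

\begin{lemma}[Velocity bound]\label{lem:vel}
The function $\cT\phi$ belongs to $C^1(\overline E)$, vanishes on $\p E$, and solves $\Delta\cT\phi=|f'|^2\omega$. The bounds \eqref{mainest} hold for $\cT\phi$ and $\omega$. The contribution of $\{|z|\geq n\}$ to $\nabla\cT\phi$ is at most $Cn^{-2/7}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: (Mass of the vorticity in discs)} The region $Z$ lies in a set $\{\rho_0\le CR^2\}$, which meets each half-line $\{\xi={\rm const}\}$ of $E_\pm$ in an initial segment. On the rest of the half-line, $\psi_\eta\geq1/2$. Hence, if $O\subset E\setminus\{\rho_0\le CR^2\}$, if $q\asymp q_0$ on $O$, and if $\Theta\geq0$, then
\be\label{slice}
\int_O\Theta(s)\,\rmd A\le Cq_0^{-2}\,\big({\rm osc}_O X\big)\;\ve\int\Theta(s)\,\rmd s .
\ee

Let $m=d|\omega|\mathbf 1_{\{|\zeta|\le2\}}$. We claim that for every disc $B_l$ of radius $l$,
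\be\label{morrey1}
m\le C\ve^{-\delta},\qquad \int_{B_l}m\,\rmd A\le C\ve^{-2\delta}\,l\min\{l,\ve\}.
\ee
The first bound is contained in \eqref{near}, and it gives the second for $l\le\ve$. In general, cut $\{1<|\zeta|\le2\}$ into the sets $\{d\le\ve\}$ and $\{d_0\le\ve^{1/2}\}$, and $O(\log\ve^{-1})$ dyadic pieces, each having $q\asymp r$ and diameter at most $Cr$ for some $r$. On the first two sets, $m\le C\ve^{-\delta}$ and $m\le C\ve^{1/2-\delta}$ respectively, so each contributes at most $C\ve^{1-\delta}l$. On a dyadic piece, \eqref{near} gives $m\le C\ve^{-\delta}r/(\ve+|s|)$, with $|s|\le C/\ve$. The oscillation of $X$ on its intersection with $B_l$ is at most $Crl$. By \eqref{slice}, the piece contributes at most $C\ve^{1-\delta}l\log\ve^{-1}$. Summing proves \eqref{morrey1}.

On the annulus $O_n=\{n\le|\zeta|\le2n\}$, $n\geq2$, we have $q\asymp1$. So \eqref{far} and \eqref{slice} give
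\be\label{morrey2}
|\omega|\le C\ve^{-\delta}n^{-4/5},\qquad\int_{B_l\cap O_n}|\omega|\,\rmd A\le C\ve^{-\delta}n^{-4/5}\,l\min\{l,\ve n^{1/2}\}.
\ee

\smallskip
\noindent\textbf{Step 2: (Summation)} By \eqref{kernel} and \eqref{fprime},
\[
\frac{|\nabla\cT\phi(\zeta)|}{d(\zeta)}\le C\int\frac{d(z)^{2k-2}m(z)}{|\zeta-z|}\,\rmd A+C\sum_{n=2,4,8,\dots}\int_{O_n}\frac{|\omega(z)|}{|\zeta-z|}\,\rmd A .
\]
Decompose dyadically in $|\zeta-z|$. By \eqref{morrey2}, the term with index $n$ is at most
\[
C\ve^{1-\delta}n^{-3/10}\log(n/\ve)\,\frac{n}{n+|\zeta|}.
\]
These terms sum to at most $C\ve^{1-2\delta}|\zeta|^{-2/7}$, and their tail is as claimed.

Consider the first integral for $|\zeta|\le4$, and write $d=d(\zeta)$. On $|z-\zeta|\le|\zeta-1|/2$ we have $d(z)\asymp d$. By \eqref{morrey1}, this part is at most $C\ve^{-2\delta}d^{2k-2}\min\{d,\ve\}\log\ve^{-1}$. On the rest, $|\zeta-z|\geq c(d+d(z))$. Summing over dyadic values $r$ of $d(z)$, and using $1/2<k<1$, we get at most
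\[
C\ve^{-2\delta}\sum_{r\le2}\frac{r^{2k-1}\min\{r,\ve\}}{d+r}\le C\ve^{1-2\delta}(d+\ve)^{2k-2}.
\]
Both parts are bounded by $C\ve^{1-3\delta}(d+\ve)^{2k-2}$. For $|\zeta|\geq4$, the first integral is at most $C\ve^{1-2\delta}/|\zeta|$. This proves the first bound in \eqref{mainest}. It also shows that \eqref{Tdef} converges absolutely, since $\mathcal G$ vanishes for $|\zeta|=1$. The source $|f'|^2\omega$ is bounded, so the regularity and the equation follow by truncating it to $\{|z|\le n\}$ and letting $n\to\infty$.

Lastly, \eqref{morrey1} and \eqref{morrey2} give
\[
\int_E|f'|^2\omega^2\,\rmd A\le C\ve^{-\delta}\int d^{2k-2}m\,\rmd A+C\ve^{1-2\delta}\sum_{n=2,4,8,\dots} n^{-1/10}\le C\ve^{1-3\delta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}: Steady Solutions}

We show that $\cT$ has a fixed point in $\cK$, and then check that it defines a solution of the original system.

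\begin{proof}
\textbf{Step 1: (Invariance)} Give $C^1(\overline E)$ the topology of $C^1$ convergence on bounded sets. The set $\cK$ is nonempty, convex and closed. Its elements have uniformly bounded gradients and Laplacians and vanish on $\p E$. They are therefore bounded in $W^{2,p}_{loc}(\overline E)$, and $\cK$ is compact.

For $\phi\in\cK$, Lemmas \ref{lem:vort} and \ref{lem:vel} give
\[
|\nabla\cT\phi|\le C\min\{\ve^{2k-1-3\delta}d,\ \ve^{1-3\delta}\},\qquad|\Delta\cT\phi|\le C\ve^{-\delta}d^{2k-1}|\zeta|^{-4/5}.
\]
We have $2k-1-3\delta>\delta$ and $1-3\delta>5/6$. Hence $\cT\cK\subset\cK$ for small $\ve$. Fix such an $\ve$.

\smallskip
\noindent\textbf{Step 2: (Continuity)} Let $\phi_j\to\phi$ in $\cK$. The wall data $g_j$ converge uniformly, because $|g_j|\le Cd^{1-k}$. The sources $Q_j$ in Lemma \ref{lem:edge} converge in $L^{3/2}$, by dominated convergence. By Appendix \ref{app:ell}, the functions $\omega_{w,j}$ and $h_j-\chi P$ are locally equicontinuous on $\overline E$ and locally precompact in $C^1$ away from $\p E$. They tend to zero at infinity uniformly in $j$. Any limit solves the corresponding problem for $\phi$, so by uniqueness the whole sequences converge.

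The fluxes converge by dominated convergence, and $\cF[h_j]\geq c\ve$. Thus $\omega_j\to\omega$ pointwise in $E$. The bound $|\omega_j|\le C\ve^{-\delta}/d$ and the tail estimate in Lemma \ref{lem:vel} give $\nabla\cT\phi_j\to\nabla\cT\phi$ pointwise. As $\cK$ is compact, the convergence holds in $\cK$. The Schauder--Tychonoff theorem now provides $\phi=\cT\phi$.

\smallskip
\noindent\textbf{Step 3: (Return to the physical domain)} The pair $(\psi,\omega)$ solves \eqref{vort1}--\eqref{vort2} and satisfies \eqref{mainest}. Away from the edge, $\psi$ is $C^{1,\gamma}$ up to the wall for all $\gamma<1$. So $g$ and $\omega$ are H\"older continuous there, and $\psi$ gains a derivative. Iterating, both functions are smooth on $\overline E\setminus\{1\}$. By Lemma \ref{lem:vort}, $p=H-|u|^2/2$ is single-valued. Hence $(u,p)$ solves \eqref{ns1}--\eqref{navier}. By \eqref{mainest}, $u-e_1=O(|x|^{-2/7})$, which gives \eqref{ns2}.

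It remains to examine the edge. Let $\Omega_r=\Omega\cap\{r<|x-x_e|<2r\}$, and let $\Omega_r'=\Omega\cap\{r/2<|x-x_e|<4r\}$. On $\Omega_r'$,
\[
|u|=|\nabla\psi|/|f'|\le Cd^{1-k}\le Cr^{(1-k)/(1+k)} .
\]
The function $\psi$ vanishes on the two faces, which are uniformly smooth after rescaling by $r$. The local $H^2$ estimate for $\Delta_x\psi=\omega$ therefore gives
\[
\|\nabla_xu\|_{L^2(\Omega_r)}\le C\|\omega\|_{L^2(\Omega_r')}+Cr^{-1}\|u\|_{L^2(\Omega'_r)}\le C\|\omega\|_{L^2(\Omega_r')}+Cr^{(1-k)/(1+k)} .
\]
Square and sum over dyadic $r$. By \eqref{mainest}, $u$ is bounded in $H^1$ near $x_e$, uniformly in $\nu$.
\end{proof}

\section{Inviscid limit and the Kutta--Joukowski lift}

\begin{thm}[Inviscid Limit and Lift]\label{thm:limit}
Let $u^\nu$ be the solutions provided by Theorem \ref{thm:exist}. Then
\be\label{conv}
\|u^\nu-U_K\|_{L^\infty(\Omega)}\le C\nu^{(k-3\delta)/2}.
\ee
If $\Gamma^\nu$ is the clockwise circulation along a fixed smooth contour $\mathcal C\subset\Omega$ around the profile, and $F^\nu$ is the force \eqref{force}, then
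\be\label{lift}
|\Gamma^\nu-\Gamma_K|\le C_{\mathcal C}\,\nu^{(1-3\delta)/2},\qquad |F^\nu-\Gamma_Ke_2|\le C\nu^{(1-3\delta)/2}.
\ee
Conversely, let any sequence of solutions have bounded Dirichlet integrals in a fixed neighborhood of $x_e$ and converge almost everywhere to some $U_\Gamma$. Then $\Gamma=\Gamma_K$.
\end{thm}

Since $k/2=\frac12-\frac{\vartheta_e}{2\pi}$ and $\delta$ may be taken arbitrarily small, this gives the Theorem of the introduction.

\begin{rem}[The angle of the edge]
The restriction $\vartheta_e<\pi/2$ has a simple meaning. The edge mode changes the total head across the wake by an amount of order at most $\ve$. At the viscous scale $d\sim\ve$, the dynamic pressure of the Kutta flow is $|U_K|^2\sim\ve^{2-2k}$. The ratio $\ve^{2k-1}$ is small precisely for an acute edge. For blunter edges our perturbative argument gives no information.
\end{rem}

\begin{rem}[Polymer-coated profiles]
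For steady flow, the dynamic boundary condition of \cite{DL} is \eqref{navier} with $\alpha=(\frac12+\mu_p/\mu_s)/R_p$. Here $R_p$ is the non-dimensional polymer size, and $\mu_p/\mu_s$ is the ratio of polymer to solvent viscosity. In the limits considered there, this coefficient does not vary with $\Rey$. So Theorems \ref{thm:exist} and \ref{thm:limit} apply to that boundary condition when it is imposed on both faces.
\end{rem}

\begin{proof}
\textbf{Step 1: Convergence to the Kutta flow.} By \eqref{fprime} and \eqref{mainest},
\be\label{pointwise}
|u^\nu-U_K|=\frac{|\nabla\phi|}{|f'|}\le C\ve^{1-3\delta}d^{1-k}(d+\ve)^{2k-2}\le C\ve^{1-3\delta}(d+\ve)^{k-1}.
\ee
This gives \eqref{conv}. At a fixed distance from the edge the error is $O(\ve^{1-3\delta})$, which gives the estimate of the circulation.

\smallskip
\noindent\textbf{Step 2: The force.} Let $e$ be a unit vector. Take a smooth, compactly supported, divergence-free field $\varphi$ which equals $e$ in a neighborhood of the profile. Multiply \eqref{ns1} by $\varphi$ and integrate outside a contour lying in that neighborhood. The pressure drops out, and we find
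\[
F^\nu\cdot e=\int_\Omega u^\nu\otimes u^\nu:\nabla_x\varphi\,\rmd x+\nu\int_\Omega u^\nu\cdot\Delta_x\varphi\,\rmd x .
\]
The same identity with $\nu=0$ holds for $U_K$, whose force is $\Gamma_Ke_2$ by the classical Kutta--Joukowski theorem \cite[\S6.4]{Batchelor}. The support of $\nabla_x\varphi$ is compact and avoids the edge. By \eqref{pointwise}, the two forces differ by $O(\ve^{1-3\delta}+\nu)$.

\smallskip
\noindent\textbf{Step 3: Exclusion of the other circulations.} Lemma \ref{lem:poinc} and Fatou's lemma give $\|U_\Gamma\|_{L^2(\Omega_r)}\le Cr$ for small $r$. If $\Gamma\neq\Gamma_K$, then $|U_\Gamma|\geq cr^{-k/(1+k)}$ on $\Omega_r$, which contradicts this as $r\to0$.
\end{proof}

\section{Discussion}

We have shown that the Kutta flow past an airfoil with an acute trailing edge is a limit of steady Navier-Stokes flows with Navier friction, and that the viscous force converges to the classical lift. Two facts combine to select it. Finite dissipation ties any departure from $\Gamma_K$ to the vorticity in the flow, through the kernel $P$ in \eqref{green}. A fixed slip length keeps that vorticity, including the part emitted by the edge, too weak to matter.

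Several questions remain open. We have not shown that every steady solution is close to $U_K$; separated flows may coexist with ours. The threshold $\nu_0$ depends on the profile, the incidence and the slip length, and we have not tracked this dependence. Doing so would indicate how small the slip length may be before stall becomes possible. Blunt edges, cusps, and the stability of these flows are also untreated. For no-slip walls the boundary vorticity is no longer of lower order, and our method does not apply.

\appendix

\section{Linear elliptic equations with divergence-free drift}\label{app:ell}

Let $L=v\cdot\nabla-\nu\Delta$ with $v$ bounded. We use the following facts from \cite[Theorems 8.1, 8.24, 8.27, 8.30 and 9.11]{GT}. The weak maximum principle holds on bounded open sets for functions that are locally $H^1$ and continuous up to the boundary. On a smooth bounded domain, the problem $L\theta=Q\in L^{3/2}$ with continuous boundary data has a unique solution in this class. Its local modulus of continuity, up to the boundary, is controlled by $\nu$, $\sup|\theta|$, $\sup|v|$, $\|Q\|_{L^{3/2}}$, the local geometry and the modulus of the data. Where $Q$ is bounded, interior $W^{2,p}$ estimates hold for all $p<\infty$.

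In particular, suppose $\tL\theta=0$ and $|\tn\psi|\le2$ on a disc of radius $\nu$ in the coordinates $(\xi,\eta)$. Rescaling the disc to unit size gives, at its center,
\be\label{gradest}
\nu|\tn\theta|\le C\sup_{\rm disc}|\theta| .
\ee
The majorants to which we apply \eqref{gradest} vary by a bounded factor on such discs.

The next estimate is Stampacchia's \cite{Stamp}. We include the proof to show that the constant does not depend on the drift.

\begin{lemma}\label{lem:stamp}
Let $v$ be bounded and divergence-free, and let $O\subset E$ be open and bounded. Let $Q\in L^{3/2}$ be supported in a disc $B$ of radius $R\le1/2$ centered on $\p E$. If $\theta\in H^1_{loc}(O)\cap C(\overline O)$ satisfies $L\theta\le Q$ in $O$ and $\theta\le0$ on $\p O$, then
\[
\theta\le C\nu^{-1}R^{2/3}\|Q\|_{L^{3/2}},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
For $j>0$, the function $\theta_j=(\theta-j)_+$ has compact support in $O$. Extend it by zero, and let $a(j)=|\{\theta_j>0\}\cap B|$. When we test with $\theta_j$, the drift term vanishes, so
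\be\label{test}
\nu\|\nabla\theta_j\|_{L^2}^2\le\int Q\theta_j\le\|Q\|_{L^{3/2}}\|\theta_j\|_{L^{12}(B)}\,a(j)^{1/4}.
\ee
Since $\theta_j$ vanishes on $B\setminus E$, a fixed fraction of $B$, we have $\|\theta_j\|_{L^{12}(B)}\le CR^{1/6}\|\nabla\theta_j\|_{L^2}$. Hence, for $j'>j$,
\[
(j'-j)\,a(j')^{1/12}\le C_Q\,a(j)^{1/4},\qquad C_Q:=C\nu^{-1}R^{1/3}\|Q\|_{L^{3/2}} .
\]
Iterating along the levels $j_*(1-2^{-i})$, $i\geq1$, shows that $a(j_*)=0$ for $j_*=CC_Q|B|^{1/6}$. Then \eqref{test} gives $\theta_{j_*}\equiv0$.
\end{proof}

\section{The weak formulation at the trailing edge}\label{app:edge}

In this appendix $\nabla$ refers to the physical variable $x$.

\begin{lemma}\label{lem:poinc}
For small $r$, every $\varphi\in H^1(\Omega_r;\mathbb R^2)$ with $\varphi\cdot\hat n=0$ on both faces satisfies $\|\varphi\|_{L^2(\Omega_r)}\le Cr\|\nabla\varphi\|_{L^2(\Omega_r)}$.
\end{lemma}

\begin{proof}
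Let $\bar\varphi$ be the mean of $\varphi$, and let $\bar n_1,\bar n_2$ be the means of $\hat n$ over the two faces of $\Omega_r$. Then $\bar\varphi\cdot\bar n_i$ is the mean of $(\bar\varphi-\varphi)\cdot\hat n$ over face $i$. By the trace and Poincar\'e inequalities, it is at most $C\|\nabla\varphi\|_{L^2(\Omega_r)}$ in absolute value. As $r\to0$, the vectors $\bar n_1,\bar n_2$ tend to linearly independent limits, because $0<\vartheta_e<\pi$. So $|\bar\varphi|\le C\|\nabla\varphi\|_{L^2(\Omega_r)}$, and Poincar\'e's inequality completes the proof.
\end{proof}

Let $u$ be a solution in the sense of \S\ref{sec:system}. We claim that
\be\label{weak}
\int_\Omega(u\cdot\nabla u)\cdot\varphi+2\nu\int_\Omega D(u):D(\varphi)+\nu\alpha\int_{\p\Omega}u\cdot\varphi=0
\ee
for every divergence-free $\varphi\in H^1(\Omega)$ with bounded support and $\varphi\cdot\hat n=0$. If $\varphi$ vanishes near $x_e$, this follows by integration by parts, because the pressure is single-valued.

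In general, write $\varphi=\nabla^\perp\Psi$ with $\Psi=0$ on $\p\Omega$. Lemma \ref{lem:poinc} and Poincar\'e's inequality give
\[
r^{-2}\|\Psi\|_{L^2(\Omega_r)}+r^{-1}\|\varphi\|_{L^2(\Omega_r)}\le C\|\nabla\varphi\|_{L^2(\Omega_r)}\to0\qquad\text{as }r\to0.
\]
Let $\chi_r$ be a standard cutoff which vanishes for $|x-x_e|\le r$ and equals one for $|x-x_e|\geq2r$. Then $\nabla^\perp(\chi_r\Psi)\to\varphi$ in $H^1$, and \eqref{weak} follows.

\begin{thebibliography}{99}

\bibitem{Amick} C. J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, \emph{Acta Math.} 161 (1988), 71--130.

\bibitem{Batchelor} G. K. Batchelor, \emph{An Introduction to Fluid Dynamics}, Cambridge University Press, 1967.

\bibitem{BS70} S. N. Brown and K. Stewartson, Trailing-edge stall, \emph{J. Fluid Mech.} 42 (1970), 561--584.

\bibitem{CWW26} R. M. Chen, D. Wang and W. Wang, Inviscid limit of steady Navier--Stokes equations with Navier friction boundary conditions in a periodic channel, arXiv:2611.31652.

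\bibitem{CMR} T. Clopeau, A. Mikeli\'c and R. Robert, On the vanishing viscosity limit for the 2D incompressible Navier--Stokes equations with the friction type boundary conditions, \emph{Nonlinearity} 11 (1998), 1625--1636.

\bibitem{Crighton} D. G. Crighton, The Kutta condition in unsteady flow, \emph{Annu. Rev. Fluid Mech.} 17 (1985), 411--445.

\bibitem{DL} T. D. Drivas and J. La, Boundary conditions and polymeric drag reduction for the Navier--Stokes equations, arXiv:1904.08481.

\bibitem{FS67} R. Finn and D. R. Smith, On the stationary solutions of the Navier--Stokes equations in two dimensions, \emph{Arch. Ration. Mech. Anal.} 25 (1967), 26--39.

\bibitem{GVM} D. G\'erard-Varet and Y. Maekawa, Sobolev stability of Prandtl expansions for the steady Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 1319--1382.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

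\bibitem{GT22} C. Gonzalez and H. E. Taha, A variational theory of lift, \emph{J. Fluid Mech.} 941 (2022), A58.

\bibitem{GI} Y. Guo and S. Iyer, Validity of steady Prandtl layer expansions, \emph{Comm. Pure Appl. Math.} 76 (2023), 3150--3232.

\bibitem{Howarth} L. Howarth, The theoretical determination of the lift coefficient for a thin elliptic cylinder, \emph{Proc. R. Soc. Lond. A} 149 (1935), 558--586.

\bibitem{Jouk} N. Joukowski, \"Uber die Konturen der Tragfl\"achen der Drachenflieger, \emph{Z. Flugtech. Motorluftschiffahrt} 1 (1910), 281--284.

\bibitem{Kon} P. Konieczny, On nonhomogeneous slip boundary conditions for 2D incompressible exterior fluid flows, arXiv:0803.1218.

\bibitem{KR} M. Korobkov and X. Ren, Leray's plane stationary solutions at small Reynolds numbers, arXiv:2105.08898.

\bibitem{KZ26} M. Korobkov and Z. Zhuang, Sharp basic velocity estimates for the plane steady Navier--Stokes equations through vorticity, arXiv:2609.30844.

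\bibitem{KRGS} A. Kumar, N. M. A. Rehman, P. Giri and R. K. Shukla, An asymptotic theory for the high-Reynolds-number flow past a shear-free circular cylinder, \emph{J. Fluid Mech.} (2021); arXiv:1711.04278.

\bibitem{Kutta} W. M. Kutta, Auftriebskr\"afte in str\"omenden Fl\"ussigkeiten, \emph{Illustrierte Aeronautische Mitteilungen} 6 (1902), 133--135.

\bibitem{Leray} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J. Math. Pures Appl.} 12 (1933), 1--82.

\bibitem{LNP} M. C. Lopes Filho, H. J. Nussenzveig Lopes and G. Planas, On the inviscid limit for two-dimensional incompressible flow with Navier friction condition, \emph{SIAM J. Math. Anal.} 36 (2005), 1130--1141.

\bibitem{Moore} D. W. Moore, The boundary layer on a spherical gas bubble, \emph{J. Fluid Mech.} 16 (1963), 161--176.

\bibitem{NS07} S. A. Nazarov and G. Sweers, A hinged plate equation and iterated Dirichlet Laplace operator on domains with concave corners, \emph{J. Differential Equations} 233 (2007), 151--180.

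\bibitem{Pomm} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Sears} W. R. Sears, Some recent developments in airfoil theory, \emph{J. Aeronaut. Sci.} 23 (1956), 490--499.

\bibitem{Stamp} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, \emph{Ann. Inst. Fourier} 15 (1965), 189--257.

\bibitem{Taha26} H. Taha, A response to ``Application of Gauss's principle to the classical airfoil lift problem'', arXiv:2601.06495.

\end{thebibliography}

\end{document}
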